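\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{\mathbf Q}\def\PP{\mathbf P}\def\V{\mathbf V}
\def\O{\mathscr O}\def\B{\mathscr B}\def\A{\mathscr A}\def\C{\mathscr C}
\def\QQ{\mathscr Q}\def\K{\mathscr K}\def\F{\mathscr F}\def\G{\mathscr G}
\def\X{\mathfrak X}\def\Y{\mathfrak Y}\def\q{\mathfrak q}\def\m{\mathfrak m}
\def\tR{\widetilde R}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}

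\begin{document}
\title{Kisin rings and an integral model of the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the normalised Kisin rings of a given discrete series type (in dimension $2$ and for $\Q_p$) are, as the residual representation varies, the completed semi-local rings of a single projective model of $\PP^1$. They are also the endomorphism rings of the $\B$-adic completions of a single lattice in a representation of $\mathrm{GL}_2(\Q_p)$. On the special fibre of the model, the reduction modulo $p$ of the Galois representations is given by rational functions. We deduce that the universal unitary completion of the corresponding locally algebraic representation generates a category equivalent to that of coherent sheaves on $\PP^1$. There is no restriction on $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

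\section*{Introduction}
Kisin's deformation rings \cite{Ki1} are defined one residual representation at a time. We show that, in dimension $2$ and for $\Q_p$, those of a given discrete series type fit together, after normalisation, into one projective curve.

Let $L$ be a finite extension of $\Q_p$, with ring of integers $\O$, uniformiser $\varpi$ and residue field $k$. Let $M$ be a $(\varphi,N,\G_{\Q_p})$-module of rank $2$ with coefficients in $L$, and let $a<b$ be integers. We assume that $M$ is either \emph{supercuspidal} (absolutely irreducible), or \emph{special} ($N\neq0$) with $b-a\geq2$. We also assume that the representation
$$\pi:=\mathrm{LL}(M)\otimes\Sym^{b-a-1}\otimes{\det}^a$$
of $G:=\mathrm{GL}_2(\Q_p)$ has a unitary central character $\delta$, and we write $\widehat\pi$ for its universal unitary completion.

Let $\PP:=\PP^1(M_{\rm dR})$ be the line of Hodge filtrations. A closed point $x$ of $\PP$ defines an absolutely irreducible representation\footnote{If $M$ is special, the filtration $\ker N$ is not admissible. At that point, $V_x$ is the representation of weights $a,b$ whose $D_{\rm pst}$ is $M$ with $N$ replaced by $0$.} $V_x$ of $\G_{\Q_p}$ of type $(M,a,b)$. The $p$-adic local Langlands correspondence attaches to it a Banach representation $\Pi_x$ of $G$, and Colmez's functor gives back $\V(\Pi_x)=V_x$. For a block $\B$ of representations of $G$ modulo $p$, let $U_\B$ be the set of $x$ such that the reduction of $V_x$ corresponds to $\B$. The \emph{Kisin ring} of $\B$ is the reduced, $\O$-flat quotient of the pseudo-deformation ring whose points of characteristic $0$ are the $V_x$, $x\in U_\B$. We denote its normalisation by $\tR_\B$.

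If $\Lambda$ is a $G$-stable lattice of $\widehat\pi$, its \emph{$\B$-adic completion} $\Lambda_\B$ is the projective limit of its finite length quotients lying in $\B$. In the supercuspidal case, Colmez, Dospinescu and Nizio{\l} \cite[th.~0.1]{CDN} proved that $\End_G(\Lambda_\B)[1/p]$ is the ring of bounded functions on an analytic open subset of $\PP$, and that $\V(\Lambda_\B)[1/p]$ is the universal family of the $V_x$, $x\in U_\B$. Our main result does not invert $p$, and it treats all blocks together. In it, $\phi$ is a Frobenius element, and $\rk\widehat\pi$ is the number of compact inductions of weights occurring in the reduction of $\widehat\pi$ (\S\,\ref{banach}).

\begin{theo}\label{main}
There exist a normal, projective, flat $\O$-model $\X$ of $\PP$, and a partition of its closed points into finite (possibly empty) sets $\X_\B$ indexed by the blocks, with the following properties.

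{\rm(i)} For every $\B$, the set $U_\B$ consists of the points that specialise into $\X_\B$, and
$$\tR_\B=\prod\nolimits_{y\in\X_\B}\widehat\O_{\X,y}.$$

{\rm(ii)} There is a lattice $\Lambda$ of $\widehat\pi$ such that $\End_G(\Lambda_\B)=\tR_\B$ for every $\B$. The $\tR_\B$-module $\V(\Lambda_\B)$ is finite, torsion-free of rank $2$, and specialises to $V_x$ at each $x\in U_\B$. It is free for all but finitely many $\B$.

{\rm(iii)} To each irreducible component $\Gamma$ of $\X_k$ is attached a representation
$$\theta_\Gamma=\chi\mu_t\oplus\chi'\mu_{t^{-1}}$$
of the Weil group whose trace takes values in $k(\Gamma)$. Here $\chi,\chi'$ are $k$-valued characters, and $t$ is algebraic over $k(\Gamma)$ but not over $k$. Put $\tau_\Gamma=\tr\theta_\Gamma(\phi)$. Let $v$ be a place of $k(\Gamma)$, and let $x$ specialise to the centre of $v$. If $v$ is a pole of $\tau_\Gamma$, the reduction of $V_x$ is absolutely irreducible. Otherwise its trace is the value of $\tr\theta_\Gamma$ at $v$. Moreover, if $e_\Gamma$ is the multiplicity of $\Gamma$ in $\X_k$, then
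$$\sum\nolimits_\Gamma e_\Gamma\,[k(\Gamma):k(\tau_\Gamma)]=\rk\widehat\pi.$$
\end{theo}

The special fibre of $\X$ is proper and connected. This allows us to pass from the $\B$-adic completions back to $\widehat\pi$, which is not admissible.

\begin{theo}\label{coh}
There is an exact, fully faithful functor $\F\mapsto\Pi(\F)$ from $\Coh(\PP)$ to unitary Banach representations of $G$, which sends $\O_\PP$ to $\widehat\pi$ and the skyscraper sheaf at $x$ to $\Pi_x$. The closed subrepresentations of $\Pi(\F)$ are exactly the $\Pi(\F')$ with $\F'\subset\F$. Thus $\Coh(\PP)$ is equivalent to the category of topological subquotients of the $\widehat\pi^{\oplus n}$.
\end{theo}

In particular, the non-zero closed subrepresentations of $\widehat\pi$ correspond bijectively to the effective divisors on $\PP$. Two of them are isomorphic if and only if the divisors have the same degree.

Theorem~\ref{main} is proved in \S\S\,\ref{model} and~\ref{fibre}, and Theorem~\ref{coh} in \S\,\ref{last}. Besides the finiteness results of Pa\v sk\=unas and Tung \cite{Pa,PT}, there are three ingredients.

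$\bullet$ The $\Pi_x$ are the cokernels of a pencil of injections $\widehat\pi\to W$ (prop.~\ref{pencil}). Hence rational functions on $\PP$ act on $\widehat\pi$ modulo representations of finite length.

$\bullet$ A maximum principle (prop.~\ref{max}): a function bounded by $1$ along the boundary of the supersingular $U_\B$ is bounded by $1$ along the boundary of every $U_\B$.

$\bullet$ A comparison between the action of the Hecke operator and that of $k(\Gamma)$ on the reduction of $\widehat\pi$ (lemma~\ref{key}).

\begin{rema}
(i) By \cite[th.~7.4.1]{dJ}, the product in th.~\ref{main}(i) is the ring of analytic functions bounded by $1$ on the tube of $\X_\B$. Inverting $p$ gives back the description by bounded functions of \cite{CDN}. It also gives the special case, which Vanhaecke \cite{Va} proved for $p>3$. We use the theorem of \cite{CDN} in \S\,\ref{cusp}, but not that of \cite{Va}. For an individual residual representation, Rozensztajn \cite{Ro} describes the locus by discs and bounds its complexity by means of the Breuil--M\'ezard conjecture. The last formula of th.~\ref{main} bounds the geometry of the whole partition.

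(ii) Theorem~\ref{coh} gives a precise form to the picture suggested in \cite[rem.~5.1]{CDN}. For $M$ supercuspidal and $(a,b)=(0,1)$, the exact sequence of prop.~\ref{pencil} is due to Pan \cite{Pan} for the first Drinfeld covering, and to Pei \cite{Pei} in general. In that setting Pei also attaches sheaves to the terms of the sequence, and shows that the proper quotients of $\widehat\pi$ have finite length.

(iii) The idea of working modulo finite length representations, and of arranging the blocks along projective lines, comes from Dotto, Emerton and Gee \cite{DEG1}. For $p\geq5$ they embed the derived category of smooth representations into sheaves on a stack of $(\varphi,\Gamma)$-modules \cite{DEG2}. We do not use this embedding.

(iv) The integer $\rk\widehat\pi$ is explicit. If $\pi=\ind_{KZ}^G\sigma$, it is the length of the reduction of $\sigma$. If $\ind_{KZ}^G\sigma=\pi\oplus(\pi\otimes\mu_{-1})$, it is half this length. For $M$ special, see rem.~\ref{rankSt}.

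(v) For the $(M,a,b)$ that we exclude, the Galois representations of that type have only finitely many semisimplifications, so there is no curve to describe.

(vi) We do not prove that the Kisin rings themselves, before normalisation, are the completed local rings of a projective curve.
\end{rema}

\subsection*{Notations}
We write:

$\bullet$ $K=\mathrm{GL}_2(\mathbf Z_p)$, $Z$ for the centre of $G$, and $\ind$ for compact induction;

$\bullet$ $\mu_\lambda$ for the unramified character with $\mu_\lambda(\phi)=\lambda$, and $\varepsilon$ for the cyclotomic character;

$\bullet$ $A=\widehat\pi$ and $H=H^0(\PP,\O(1))$.

All representations of $G$ and of $KZ$ have central character $\delta$, and all morphisms are continuous. ``Almost all'' means all but finitely many.

\section{Finitely generated representations and $\B$-adic completion}

\subsection{Compact inductions}
A \emph{weight} is an irreducible smooth $k$-representation $\sigma$ of $KZ$. There are finitely many. Put $I(\sigma)=\ind_{KZ}^G\sigma$. We use the following results of Barthel--Livn\'e and Breuil \cite{BL,Br1} (see \cite[\S\S\,1.1, 2.2]{CDN}).

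The ring $\End_GI(\sigma)$ is a polynomial ring $k[T]$, over which $I(\sigma)$ is free. Every non-zero subrepresentation contains $Q\cdot I(\sigma)$ for some $Q\neq0$, and $I(\sigma)/Q$ has finite length. If $P$ is monic and irreducible, the constituents of $I(\sigma)/P$ lie in a single block $\B(\sigma,P)$, which is supersingular if and only if $P=T$. Each block comes from finitely many pairs $(\sigma,P)$.

Let $\A$ be the category of finitely generated, smooth, $\O$-torsion representations of $G$. Each object is a quotient of the compact induction of a finite $\O[KZ]$-module. It therefore has a finite filtration, which we call \emph{standard}, whose graded pieces are either of finite length or of the form $I(\sigma)$. So $\A$ is abelian and its objects are noetherian.

Let $\QQ$ be the quotient of $\A$ by the objects of finite length. Every object of $\QQ$ has finite length. The simple objects are the $I(\sigma)$, and $\End_\QQ I(\sigma)=k(T)$. The \emph{rank} $\rk X$ of $X\in\A$ is its length in $\QQ$.

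\subsection{Banach representations}\label{banach}
A \emph{lattice} of a unitary Banach representation $X$ is an open, bounded $\O[G]$-submodule $X^+$. Let $\C$ be the category of those $X$ for which $X^+/\varpi\in\A$, and put $\rk X=\rk(X^+/\varpi)$. Neither the condition nor the rank depends on the lattice: if $\varpi X_2^+\subset X_1^+\subset X_2^+$, the two reductions are extensions of the same two objects.

\begin{lemm}
Morphisms in $\C$ have closed image, $\C$ is abelian, and $\rk$ is additive in exact sequences.
\end{lemm}
\begin{proof}
Let $f:X\to Y$ be a morphism. The images of $Y^+\cap\varpi^{-j}f(X^+)$ in $Y^+/\varpi$ increase with $j$, so they are constant for $j\geq n$, say. Then
$$Y^+\cap f(X)\subset\varpi^{-n}f(X^+)+\varpi(Y^+\cap f(X)).$$
Iterating, and using that $X^+$ is complete, gives $Y^+\cap f(X)\subset\varpi^{-n}f(X^+)$. So $f$ is strict. If $X\subset Y$ is a closed subrepresentation, the lattices induced by $Y^+$ on $X$ and on $Y/X$ give a short exact sequence modulo $\varpi$. The other assertions follow.
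\end{proof}

We write $\C_0$ for the Serre subcategory of objects of rank $0$. It contains the $\Pi_x$. The universal unitary completion of a finitely generated locally algebraic representation is its completion with respect to a finitely generated $\O[G]$-module spanning it, so it lies in $\C$. In particular $A\in\C$.

\subsection{The functors $m_\B$}
Let $J_\B$ be the sum of the injective envelopes of the elements of $\B$ among locally finite representations. Let $E_\B$ be the ring opposite to $\End_GJ_\B$, and $Z_\B$ its centre. If $X$ is an object of $\A$ or a lattice, put
$$m_\B(X)=\Hom_G(X,J_\B)^\vee,$$
where $^\vee$ is the Pontryagin dual. If $X\in\C$, put $m_\B(X)=m_\B(X^+)[1/p]$. We need the following facts.

\smallskip
(B1) The functor $m_\B$ identifies the finite length representations in $\B$ with the finite length $E_\B$-modules, and $m_\B(X)$ is the compact module corresponding to $X_\B$. In particular $\End_G(X_\B)=\End_{E_\B}m_\B(X)$. The representation $J_\B$ is injective among all smooth representations, so $m_\B$ and $X\mapsto\V(X_\B)$ preserve strict exact sequences \cite[\S\,2, prop.~5.16]{Pa}, \cite[\S\,2.1]{CDN}.

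(B2) The ring $Z_\B$ is complete, local and noetherian, with finite residue field, and $E_\B$ is finite over it. There is a pseudo-character $\mathrm t_\B:\G_{\Q_p}\to Z_\B$ such that $\mathrm t_\B(g)$ acts on $\V(X_\B)$ by $g+\delta\varepsilon(g)g^{-1}$. The resulting map from the pseudo-deformation ring to $Z_\B$ is finite, and bijective after inverting $p$ \cite[\S\,1]{PT}. The $Z_\B$-modules $m_\B(X)$ and $\V(X_\B)$ are finite if $X$ is in $\A$ or is a lattice \cite[cor.~2.4 and its proof]{CDN}.

(B3) Let $\m$ be a maximal ideal of $Z_\B[1/p]$, with residue field $L$, attached to an absolutely irreducible $L$-representation $V$. The finite length Banach representations killed by a power of $\m$ form a category equivalent to that of finite length modules over the completion $\widehat Z_\m$. The simple object is the representation attached to $V$ \cite[cor.~6.16]{PT} (see also \cite[\S\,5.2]{CDN}). In other words, the $\m$-adic completion of $E_\B[1/p]$ is a matrix algebra over $\widehat Z_\m$.

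(B4) We have $m_\B(I(\sigma))=\bigoplus_P\varprojlim_n m_\B(I(\sigma)/P^n)$, the sum being over the $P$ with $\B(\sigma,P)=\B$. Each summand is a non-zero finite free module over the completion $k[T]_P$. The module $\V(I(\sigma)/P^n)$ is free over $k[T]/P^n=\End_G(I(\sigma)/P^n)$. If $P\neq T$, it has rank $1$ and is given by $\chi_\sigma\mu_T$, for a $k$-valued character $\chi_\sigma$ depending only on $\sigma$ \cite[\S\,1.5]{Ki2}, \cite[\S\,2.2]{CDN}. Hence, for $P\neq T$ and $g$ in the Weil group, $\mathrm t_\B(g)$ acts on the $P$-summand by
\begin{equation}\label{theta}
\vartheta_\sigma(g):=\chi_\sigma\mu_T(g)+\chi'_\sigma\mu_{T^{-1}}(g)\in k[T,T^{-1}],\qquad\chi'_\sigma=\delta\varepsilon\chi_\sigma^{-1}.
\end{equation}

A finite extension $L'/L$ splits $\B$ into finitely many blocks $\B'$. The product of the $Z_{\B'}$ is $Z_\B\otimes\O_{L'}$, and the product of the $E_{\B'}$ is Morita equivalent to $E_\B\otimes\O_{L'}$. This is how one passes from absolutely irreducible representations, for which some of the references are written, to arbitrary blocks. All our constructions in \S\,\ref{pencils} commute with such extensions.

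\smallskip
The module $m_\B(I(\sigma))$ is finite over both $Z_\B$ and $\prod_Pk[T]_P$, whose actions commute. So its dimension over $Z_\B$ is at most $1$. For each $\B$ we can therefore fix an element $u$ of the maximal ideal of $Z_\B$ such that all the $m_\B(I(\sigma))/u$ are finite. Then $m_\B(X)$ is finite over $\O[[u]]$ if $X$ is in $\A$ or is a lattice. For an $\O[[u]]$-module $N$, we write $N^\circ$ for its localisation at the prime ideal $(\varpi)$. We put $m_\B^\circ(X)=m_\B(X)^\circ$.

\begin{lemm}\label{detect}
Let $X$ be an object of $\A$ or of $\C$.

{\rm(i)} If $m_\B(X)=0$ for all $\B$, then $X=0$.

{\rm(ii)} The following are equivalent: $\rk X=0$; $m_\B^\circ(X)=0$ for all $\B$; $m_\B^\circ(X)=0$ for all supersingular $\B$. They imply that $m_\B(X)=0$ for almost all $\B$.
\end{lemm}
\begin{proof}
Suppose $X\in\A$. If $X\neq0$, it has an irreducible quotient, which gives (i). Part (ii) follows from a standard filtration and (B4) with $P=T$. If $X\in\C$, the module $m_\B(X^+)$ has no $\varpi$-torsion and its reduction is $m_\B(X^+/\varpi)$. We conclude by Nakayama's lemma.
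\end{proof}

Thus the $m_\B^\circ$ form a jointly faithful family of exact functors on $\QQ$ and on $\C/\C_0$. For $X\in\C$, the condition $m_\B^\circ(X)=0$ means that $\dim_Lm_\B(X)<\infty$.

\section{A pencil of representations}\label{pencils}
Recall that the $V_x$, $x\in\PP(\overline L)$, are pairwise non-isomorphic. For $x\in\PP(L)$, the description of the locally algebraic vectors of $\Pi_x$ \cite[chap.~VI]{Co2}, \cite{Em2} gives
\begin{equation}\label{mult1}
\dim_L\Hom_G(A,\Pi_x)=1.
\end{equation}

\begin{prop}\label{pencil}
There exist $W\in\C$ and a linear map $H\to\Hom_G(A,W)$ with the following property. After any finite extension of $L$, if $s\in H$ is non-zero and vanishes at $x$, there is an exact sequence
$$0\to A\xrightarrow{\ s\ }W\to\Pi_x\to0.$$
\end{prop}

\subsection{The supercuspidal case}\label{cusp}
We use three known results.

$\bullet$ There is an admissible locally analytic representation $E$, containing $\pi\otimes H$, such that $E/(\pi\otimes s)\cong\Pi_x^{\rm an}$ for all $s$ as above \cite[th.~0.6, 0.8]{Co3}.

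$\bullet$ The universal completion of $\Pi_x^{\rm an}$ is $\Pi_x$. Moreover $\Pi_x^{\rm an}$ is spanned, as an abstract vector space, by the $G$-translates of a bounded subset\footnote{This reflects the fact that $\Pi_x^{\rm an}$ is a quotient of $D^\dagger\boxtimes\PP^1$, together with the formula $D^{(0,r/p]}=\sum_{i=0}^{p-1}\left(\begin{smallmatrix}p&i\\0&1\end{smallmatrix}\right)D^{(0,r]}$ for small $r$.} \cite[th.~0.2 and chap.~VII]{CD}.

$\bullet$ The quotient of $Z_\B[1/p]$ acting faithfully on $m_\B(A)$ is regular of pure dimension $1$. The module $m_\B(A)$ is flat over it, and its fibres are the $m_\B(\Pi_{x'})$, $x'\in U_\B$ \cite[lem.~5.3, th.~5.4]{CDN}.

\smallskip
Bounded sets lift along surjections of spaces of compact type, and are relatively compact. Since $E$ is an extension of some $\Pi_x^{\rm an}$ by $\pi$, it contains a compact $\O[KZ]$-module $\Omega$ whose translates span it. The map $\bigoplus_{g\in G/KZ}g\Omega[1/p]\to E$ is then a continuous surjection of LB-spaces, hence open \cite[prop.~8.8]{Sch}. So $E^+=\sum_gg\Omega$ is open in $E$.

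Every continuous invariant seminorm on $E$ is bounded on $E^+$. Thus $W=(\varprojlim E^+/\varpi^n)[1/p]$ is the universal completion of $E$. The image of $\Omega$ in the discrete module $E^+/\varpi$ is finite, so $W\in\C$. Each $s$ induces a map $A\to W$. Its image is closed, so its cokernel is the universal completion of $E/(\pi\otimes s)$, that is, $\Pi_x$.

It remains to see that $s$ is injective. If $x'\neq x$, the composite $A\xrightarrow{s}W\to\Pi_{x'}$ is non-zero, since $\pi\otimes s$ injects into $\Pi_{x'}^{\rm an}$. So $m_\B(\ker s)$ maps to $0$ in every fibre of $m_\B(A)$, except perhaps the one at $x$. But $m_\B(A)$ is projective over a reduced Jacobson ring without isolated points. Hence $m_\B(\ker s)=0$ for all $\B$, and $\ker s=0$. \qed

\subsection{The special case}
Here $\pi=\mathrm{St}\otimes S$, where $S$ is locally algebraic of dimension $b-a$. Let $\Sigma\supset\pi$ be the locally analytic Steinberg representation of the same weight. Breuil \cite{Br2} attaches to each continuous homomorphism $\ell:\Q_p^*\to L$ an extension $\Sigma_\ell$ of $S$ by $\Sigma$, whose class is linear in $\ell$. We use two known results.

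$\bullet$ The universal completion of $\Sigma$ is $A$ \cite{Br2,Em1}.

$\bullet$ If $\ell\neq0$, the universal completion of $\Sigma_\ell$ is $\Pi_x$, where $L\ell\mapsto x$ is the isomorphism of projective lines given by the $\mathscr L$-invariant \cite{Br2,Co1,Co2}. For $\ell=v_p$, the extension is pushed out from the locally algebraic principal series containing $\pi$, and this is the theorem of Berger and Breuil \cite{BB}.

\smallskip
Identify $H$ with the dual of $\Hom(\Q_p^*,L)$. Pushing the $\Sigma_\ell$ out to $A$, we get an extension of (non-unitary) Banach representations
$$0\to A\otimes H\to E\to S\to0$$
such that $E/(A\otimes s)$ has universal completion $\Pi_x$.

Let $C_0=\ind_{KZ}^GS$ and $C_1$ be the spaces of finitely supported $0$-chains and oriented $1$-chains of the Bruhat--Tits tree, with coefficients in $S$. The homology and the compactly supported cohomology of the tree give exact sequences
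$$0\to C_1\to C_0\to S\to0,\qquad C_0\to C_1\to\pi\to0.$$
The second one implies
\begin{equation}\label{ineq}
\rk A+\rk\widehat C_0\geq\rk\widehat C_1.
\end{equation}

Put $E'=E\times_SC_0$, an extension of $C_0$ by $A\otimes H$. Choose a linear lift $\iota:S\to E'$ of the copy of $S$ at the origin, and a lattice $\Lambda_1$ of $A\otimes H$. The maps $g\iota-\iota g:S\to A\otimes H$, for $g\in K$, are uniformly bounded. So $\Lambda_1\oplus\iota(S^+)$ is stable under $KZ$ for a small enough $K$-stable lattice $S^+$ of $S$. Then $\Lambda_1\oplus\bigoplus_{g\in G/KZ}g\,\iota(S^+)$ is stable under $G$. Completing it gives the universal completion $X$ of $E'$, and an exact sequence in $\C$
$$0\to A\otimes H\to X\to\widehat C_0\to0.$$

The kernel of $E'\to E$ is $C_1$. Let $W$ be the cokernel of $\widehat C_1\to X$, and consider
$$\beta_s:\widehat C_1\to X/(A\otimes s).$$
Its cokernel is $W/s(A)$. This is the universal completion of $E/(A\otimes s)$, hence is $\Pi_x$, of rank $0$. By \eqref{ineq}, the kernel of $\beta_s$ has rank $0$.

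Now $C_1$ is a direct summand of $\ind_{IZ}^GS$, where $I$ is the Iwahori subgroup. The completion of the latter has a reduction filtered by representations $I(\sigma)$, which have no non-zero subobject of finite length. So $\widehat C_1$ has no non-zero subobject of rank $0$, and $\beta_s$ is injective. Thus $A\otimes s$ meets the image of $\widehat C_1$ trivially, which means that $s:A\to W$ is injective. \qed

\begin{rema}\label{rankSt}
The proof shows that \eqref{ineq} is an equality. The completion of $\ind_{IZ}^GS=C_1\oplus(C_1\otimes\mu_{-1})$ has rank $2(b-a)$, because the principal series of $\mathrm{GL}_2(\mathbf F_p)$ over $k$ have length $2$. Hence $\rk\widehat\pi=b-a-\mathrm{length}(\Sym^{b-a-1}k^2)$.
\end{rema}

\subsection{The $\B$-adic completion of the pencil}
Let $R_\B$ be the image of $Z_\B[1/p]$ in $\End m_\B(A)$.

\begin{prop}\label{local}
{\rm(i)} The ring $R_\B$ is regular of pure dimension $1$, or zero. The functor $N\mapsto N\otimes_{R_\B}m_\B(A)$, from finite $R_\B$-modules to $E_\B[1/p]$-modules, is exact and fully faithful. Its image is stable under subobjects.

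{\rm(ii)} There is a flat morphism $j_\B:\Spec R_\B\to\PP$ such that $m_\B(W)=j_\B^*\O(1)\otimes m_\B(A)$, compatibly with the maps given by $H$. It induces a bijection from the closed points onto $U_\B$, and isomorphisms of the completed local rings. The fibre of $m_\B(A)$ at $x$ is $m_\B(\Pi_x)$.
\end{prop}
\begin{proof}
Put $m=m_\B(A)$ and $m'=m_\B(W)$. Let $\m$ be a maximal ideal of $Z_\B[1/p]$ in the support of $m\oplus m'$, and denote $\m$-adic completions by a hat. We enlarge $L$ as needed, so that $\m$ has residue field $L$.

There is at most one $x$ for which $m_\B(\Pi_x)$ is non-zero at $\m$, since $\m$ determines $\tr V_x$. So some $s_0\in H$ induces an isomorphism $\widehat m\to\widehat m'$. Complete it to a basis $s_0,s_1$ of $H$. Let $\lambda$ be an eigenvalue of $s_0^{-1}s_1$ on $m/\m m$, and let $x$ be the zero of $s=s_1-\lambda s_0$. The cokernel of $s$ is non-zero at $\m$, so $\m$ is the ideal attached to $V_x$.

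By (B3), $\widehat m$ corresponds under Morita equivalence to a finite $\widehat Z_\m$-module. This module is cyclic by \eqref{mult1}, so it is $\widehat R_\B$. The endomorphism $z=s_0^{-1}s$ is then an element of $\widehat R_\B$. By prop.~\ref{pencil}, it is not a zero divisor, and $\widehat R_\B/z=L$. Hence $\widehat R_\B=L[[z]]$.

It follows that $R_\B$ is regular of pure dimension $1$, that $m$ is faithful and projective over it, and that $E_\B[1/p]\to\End_{R_\B}m$ is surjective. Morita theory gives (i).

The module $m'$ is locally isomorphic to $m$. So $m'=\mathfrak n\otimes m$, for an invertible $R_\B$-module $\mathfrak n$ generated by $H$. This defines $j_\B$. It sends $\m$ to $x$, and the uniformiser $s/s_0$ at $x$ to $z$. Finally, every $x\in U_\B$ occurs, since $m_\B(\Pi_x)$ is a quotient of $m'$.
\end{proof}

\subsection{The functor $\F\mapsto\Pi(\F)$}
Let $\mathscr T$ be the category of finite sums of copies of $\O_\PP$ and $\O(1)$. By Beilinson's theorem \cite{Bei}, the bounded homotopy category of $\mathscr T$ is $D^b(\Coh\PP)$. The pencil defines an additive functor $\mathscr T\to\C$, with $\O_\PP\mapsto A$ and $\O(1)\mapsto W$. It extends to a triangulated functor $\Pi:D^b(\Coh\PP)\to D^b(\C)$.

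By prop.~\ref{local}, we have functorially
\begin{equation}\label{complete}
m_\B(\Pi(\F))=j_\B^*\F\otimes_{R_\B}m_\B(A).
\end{equation}
If $\F$ is a sheaf, the right side lies in degree $0$, by flatness. So does $\Pi(\F)$, by lemma~\ref{detect}. We obtain an exact functor $\Pi:\Coh\PP\to\C$. It is faithful because the $U_\B$ cover the closed points of $\PP$. It sends the skyscraper sheaf at $x$ to $\Pi_x$, by prop.~\ref{pencil} applied over the residue field of $x$.

\begin{lemm}\label{cofinite}
{\rm(i)} $\Pi(\F)$ has rank $0$ if and only if $\F$ is torsion. If $\F$ is locally free, $\Pi(\F)$ has no non-zero subobject of rank $0$.

{\rm(ii)} If $N\subset\Pi(\F)$ is closed and $\Pi(\F)/N$ has rank $0$, then $N=\Pi(\F')$ for some $\F'\subset\F$.
\end{lemm}
\begin{proof}
Part (i) follows from \eqref{complete} and lemma~\ref{detect}. In (ii), $m_\B(N)$ corresponds to a submodule of $j_\B^*\F$ of finite colength, equal to $j_\B^*\F$ for almost all $\B$. By prop.~\ref{local}(ii), these submodules come from a subsheaf $\F'$. The subobjects $N$ and $\Pi(\F')$ have the same image under every $m_\B$, so they are equal.
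\end{proof}

\section{The integral model}\label{model}

\subsection{A maximum principle}
Let $R_\B^+$ be the image of $Z_\B$ in $R_\B$. By (B2) and prop.~\ref{local}, its normalisation is the ring $\tR_\B$ of the introduction. This ring is finite over $\O[[u]]$ and satisfies $\tR_\B[1/p]=R_\B$. It is a finite product of normal, complete, local domains of dimension $2$.

An \emph{end} of $\B$ is a height one prime $\q$ of $\tR_\B$ containing $\varpi$. It defines an absolute value $|\ |_\q$, extending that of $L$, on a factor of the total ring of fractions $\Frac R_\B$. The ring $\tR_\B^\circ$ consists of the $h\in\Frac R_\B$ with $|h|_\q\leq1$ for all ends $\q$ of $\B$.

For an effective divisor $D$ on $\PP$, put $A_D=\Pi(\O(-D))\subset A$. Let $\K$ be the endomorphism ring of $A$ in $\C/\C_0$. By lemmas~\ref{cofinite} and~\ref{detect},
$$L(\PP)\ \subset\ \K=\varinjlim\nolimits_D\Hom_G(A_D,A)\ \subset\ \prod\nolimits_\B\Frac R_\B,$$
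where $L(\PP)$ is embedded through the $j_\B^*$. Let $\K^+$ be the ring of $h\in\K$ with $|h|_\q\leq1$ for all ends of all blocks.

\begin{prop}\label{max}
Let $\Lambda$ be a lattice of $A$. There is an integer $c$ with the following property. If $h\in\K$ satisfies $|h|_\q\leq1$ for all ends of supersingular blocks, then $\varpi^ch$ preserves $m_\B^\circ(\Lambda)$ for every $\B$, and $h\in\K^+$.
\end{prop}
\begin{proof}
Let $f:A_D\to A$ be an element of $\K$. The quotient
$$X_f=(\Lambda+f(\Lambda\cap A_D))/\Lambda$$
is an object of $\A$. We have $m_\B^\circ(\Lambda\cap A_D)=m_\B^\circ(\Lambda)$, because $A/A_D$ has rank $0$. So $m_\B^\circ(X_f)=0$ if and only if $f$ preserves $m_\B^\circ(\Lambda)$. By lemma~\ref{detect}, if this holds for the supersingular blocks, it holds for all blocks.

There are finitely many supersingular blocks. Choose $c$ with $\varpi^c\tR_\B\subset R_\B^+$ for each of them. The preceding paragraph applies to $f=\varpi^ch^n$, for every $n\geq1$. So $f$ preserves every $m_\B^\circ(\Lambda)$. It is therefore integral over $\O[[u]]^\circ$, and $|\varpi^ch^n|_\q\leq1$ for every end $\q$. Letting $n$ grow gives $|h|_\q\leq1$.
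\end{proof}

\begin{coro}
The set $\mathscr S$ of absolute values induced on $L(\PP)$ by the ends of all blocks is finite and non-empty. Their residue fields are transcendental over $k$.
\end{coro}
\begin{proof}
Let $\mathscr S_0$ be the finite subset coming from supersingular blocks. Suppose there is $\xi\in\mathscr S\setminus\mathscr S_0$. Weak approximation gives $f\in L(\PP)$ with $|f|_\xi>1$ and $|f|<1$ on $\mathscr S_0$, contradicting prop.~\ref{max}. So $\mathscr S=\mathscr S_0$. It is non-empty because $A\neq0$.

The residue field of $\xi\in\mathscr S$ embeds in that of an end, which is a local field. If it were algebraic over $k$, it would be finite. As $\xi$ is discrete, the completion of $L(\PP)$ would then be a finite extension of $L$, which is absurd.
\end{proof}

Hence there is a unique normal, projective, flat model $\X$ of $\PP$ over $\O$ whose special fibre has its irreducible components given by $\mathscr S$. It is obtained by blowing up and then contracting \cite[th.~8.3.26, 8.3.36]{Liu}. Its special fibre is connected, by Zariski's connectedness theorem.

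\subsection{The completed local rings of $\X$}
The following proposition proves th.~\ref{main}(i).

\begin{prop}\label{rings}
Each $j_\B$ extends to a morphism $\Spec\tR_\B\to\X$. The morphism $\coprod_\B\Spec\tR_\B\to\X$ is bijective on closed points, and induces isomorphisms of their completed local rings.
\end{prop}
\begin{proof}
Let $\Y_\B$ be the normalisation of the closure of the graph of $j_\B$ in $\X\times_\O\Spec\tR_\B$. It is proper and birational over $\Spec\tR_\B$, with generic fibre $\Spec R_\B$. Put $\Y=\coprod_\B\Y_\B$.

An irreducible component of $\Y_k$ is either the strict transform of an end, or an \emph{exceptional} proper curve. In both cases it dominates a component of $\X_k$. In the first case this is the definition of $\mathscr S$. In the second, the curve is finite over $\X_k$.

Let $y'$ be a closed point of $\Y$, with image $y$. If $(\varpi,f)$ is a system of parameters at $y$, it is also one at $y'$, by what precedes. So $\widehat\O_{\X,y}\to\widehat\O_{\Y,y'}$ is a finite map of normal domains of dimension $2$. It is injective, of some degree $d(y')\geq1$, and flat after inverting $p$.

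Fix a closed point $y$ of $\X$, and a closed point $x$ of $\PP$ specialising to it. The fibre of $\Y_L\to\PP$ at $x$ has degree $\sum_{y'\mapsto y}d(y')$. By prop.~\ref{local}(ii), this degree is $1$. So exactly one point $y'$ lies over $y$, and $d(y')=1$. By normality, $\widehat\O_{\X,y}=\widehat\O_{\Y,y'}$.

It remains to exclude exceptional curves. By what we have just proved, each formal branch of $\X_k$ at a closed point lies under exactly one formal branch of $\Y_k$. Suppose an exceptional curve dominates a component $\Gamma$. Being proper, it has a branch over every branch of $\Gamma$. But $\Gamma$ is also dominated by the strict transform of an end, which provides a second branch over some branch of $\Gamma$. This is a contradiction. So $\Y_\B$ is finite and birational over the normal scheme $\Spec\tR_\B$, hence equal to it.
\end{proof}

We let $\X_\B$ be the image of the set of closed points of $\Spec\tR_\B$.

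\subsection{The lattice $\Lambda$}
\begin{prop}\label{lattice}
There is a lattice $\Lambda$ of $A$ such that $m_\B(\Lambda)$ is stable under $\tR_\B$ for every $\B$.
\end{prop}
\begin{proof}
Start with any lattice $\Lambda_0$. Consider the lattices
$$\Lambda'=\Lambda_0+\sum\nolimits_ih_i(\Lambda_0\cap A_{D_i}),$$
for finitely many $h_i:A_{D_i}\to A$ in $\K^+$. By prop.~\ref{max}, $m_\B^\circ(\Lambda')\subset\varpi^{-c}m_\B^\circ(\Lambda_0)$ for all $\B$. So $\rk(\Lambda'/\Lambda_0)\leq c\rk A$. Choose $\Lambda'$ for which this rank is maximal. Then $m_\B^\circ(\Lambda')=\K^+\cdot m_\B^\circ(\Lambda_0)$, which is stable under $\K^+$.

Fix $\B$ and put $m=m_\B(\Lambda')$. It is a finite torsion-free $\O[[u]]$-module. Its reflexive hull is $m^\natural=m[1/p]\cap m^\circ$, and $m^\natural/m$ is finite. We claim that $m^\natural$ is stable under $\tR_\B$.

Choose $n$ with $\varpi^n\tR_\B\subset R_\B^+$. Let $f\in L(\PP)$ be regular at the points of $\X_\B$. By weak approximation on $\mathscr S$, there is $f'\in L(\PP)\cap\K^+$ with $f-f'\in\varpi^n\tR_\B^\circ$. So $f$ preserves $m^\circ$, and hence $m^\natural$. Such functions $f$ are dense in $\tR_\B$, by prop.~\ref{rings}, and the stabiliser of $m^\natural$ in $\tR_\B$ is closed. This proves the claim.

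Suppose that $\B$ does not occur in the finite length pieces of a given standard filtration of $\Lambda'/\varpi$. Then $m/\varpi$ has no $u$-torsion, by (B4). So $m$ is free over $\O[[u]]$, and $m=m^\natural$.

For each of the finitely many other blocks, the largest $\tR_\B$-module contained in $m$ is an $E_\B$-submodule of finite index. By (B1), it is the kernel of $m\to m_\B(Q_\B)$ for a finite length quotient $Q_\B$ of $\Lambda'$ lying in $\B$. We take $\Lambda=\ker(\Lambda'\to\bigoplus Q_\B)$.
\end{proof}

\begin{proof}[Proof of th.~\ref{main}{\rm(ii)}]
By (B1) and prop.~\ref{local}, $\End_G(\Lambda_\B)$ is a subring of $R_\B$. It contains $\tR_\B$ and is finite over it, so it equals $\tR_\B$.

The module $\V(\Lambda_\B)$ is finite and has no $\varpi$-torsion. Its fibre at $x\in U_\B$ is $\V(\Pi_x)=V_x$. So $\V(\Lambda_\B)[1/p]$ is projective of rank $2$ over $R_\B$.

For almost all $\B$, the module $\V(\Lambda_\B)/\varpi$ is a successive extension of modules $\V(I(\sigma)_\B)$. These have no non-zero finite submodule, so $\V(\Lambda_\B)$ has depth $2$. Also, $\tR_\B$ is regular for almost all $\B$, since $\X$ has finitely many singular points. The Auslander--Buchsbaum formula then gives freeness.
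\end{proof}

From now on we fix $\Lambda$ as in prop.~\ref{lattice}.

\section{The special fibre}\label{fibre}

\subsection{Rational functions and Hecke operators}
Let $h:A_D\to A$ be in $\K^+$. It preserves every $m_\B^\circ(\Lambda)$. So if $\Lambda'=\Lambda\cap h^{-1}(\Lambda)$, the map $\Lambda'/\varpi\to\Lambda/\varpi$ induced by the inclusion is an isomorphism in $\QQ$. Thus $h$ defines an endomorphism of $\Lambda/\varpi$ in $\QQ$. This is an action of the commutative ring $\K^+$, as one checks after applying the $m_\B^\circ$.

Fix a component $\Gamma$ of $\X_k$, and put $\kappa=k(\Gamma)$. The ring $L(\PP)\cap\K^+$ is a semi-local principal ideal domain. Let $\varpi_\Gamma$ generate its maximal ideal attached to $\Gamma$, and let $\Lambda_\Gamma\in\QQ$ be the cokernel of $\varpi_\Gamma$ on $\Lambda/\varpi$. Then $\K^+$ acts on $\Lambda_\Gamma$, and $L(\PP)\cap\K^+$ acts through $\kappa$.

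A place $v$ of $\kappa$ has a centre $y(v)\in\Gamma$. We write $v\in\B$ if $y(v)\in\X_\B$. By prop.~\ref{rings}, the ends of $\B$ lying over $\Gamma$ correspond to the places $v\in\B$. The end attached to $v$ has residue field the completion $\kappa_v$. It has $\varpi_\Gamma$ as a uniformiser, because $\widehat\O_{\Gamma,y(v)}$ is reduced. Therefore
$$m_\B^\circ(\Lambda_\Gamma)=\bigoplus\nolimits_{v\in\B}m_v,$$
where $m_v$ is a non-zero finite dimensional $\kappa_v$-vector space. An element $h$ of $\K^+$ or of $Z_\B$ acts on $m_v$ through its residue $h_v\in\kappa_v$.

On the other hand, let $F$ be a finite extension of $k(T)$. Call a place $w$ of $F$ \emph{finite} if it lies over an irreducible polynomial $P_w$. By (B4),
$$m_\B^\circ(F\otimes_{k(T)}I(\sigma))=\bigoplus\nolimits_wn_w.$$
The sum is over the finite places with $\B(\sigma,P_w)=\B$, and $n_w$ is a non-zero finite dimensional $F_w$-vector space. The natural topologies of $m_v$ and $n_w$ are those they have as finite dimensional $k((u))$-vector spaces.

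\begin{lemm}\label{key}
{\rm(i)} Every chain of $\K^+$-stable subobjects of $\Lambda_\Gamma$ can be refined to a stable chain $0=X_0\subset\dots\subset X_n=\Lambda_\Gamma$ with
$$X_i/X_{i-1}=F_i\otimes_{k(T)}I(\sigma_i).$$
Here $F_i$ is a finite extension of $k(T)$, and $\K^+$ acts through a ring homomorphism $\K^+\to F_i$. This makes $F_i$ a finite extension of $\kappa$.

{\rm(ii)} We have $m_\B^\circ(X_i)=\bigoplus_{v\in\B}X_{i,v}$, for $\kappa_v$-subspaces $X_{i,v}$ of $m_v$. The quotient $X_{i,v}/X_{i-1,v}$ is the sum of the $n_w$ over the finite places $w$ of $F_i$ above $v$. The field $\kappa_v$ acts on $n_w$ through its inclusion in $F_{i,w}$.

{\rm(iii)} Every place of $\kappa$ lies under a finite place of some $F_i$.
\end{lemm}
\begin{proof}
(i) Socles and their isotypic parts are stable under endomorphisms. So we first obtain graded pieces $N\otimes_{k(T)}I(\sigma)$, where $N$ is a $\K^+\otimes k(T)$-module of finite dimension over $k(T)$. We refine by a composition series of $N$, whose factors are fields. Both $\kappa$ and $F_i$ are function fields in one variable over $k$, so $F_i/\kappa$ is finite.

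(ii) The subspace $m_\B^\circ(X_i)$ is closed, being a $k((u))$-subspace. It is stable under $\kappa$, which is dense in $\prod_{v\in\B}\kappa_v$. So it is a module over this product, which gives the first assertion.

Let $n_w$ be a summand of $m_\B^\circ(X_i/X_{i-1})$. The field $\kappa$ acts on it through $\kappa\to F_{i,w}$. By continuity, $\prod_{v\in\B}\kappa_v$ acts on it through a continuous homomorphism to $F_{i,w}$ extending this map. Such a homomorphism factors through a single $\kappa_v$, and then $v$ is the restriction of $w$. Letting $\B$ vary gives the remaining assertions.

(iii) This follows from (ii), since $m_v\neq0$.
\end{proof}

\begin{lemm}\label{glue}
Suppose given $a_i\in F_i$ for each $i$, and $c_v\in\kappa_v$ for each $v$. Assume that, for each $i$ and almost all places $w$ of $F_i$, we have $a_i=c_v$ in $F_{i,w}$, where $v$ lies under $w$. Then the $a_i$ are all equal to one element of $\kappa$.
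\end{lemm}
\begin{proof}
Choose $v$ such that the equality holds for all $i$ and all $w$ above $v$. Then $a_i\otimes1=1\otimes c_v$ in $F_i\otimes_\kappa\kappa_v=\prod_{w|v}F_{i,w}$. This forces $a_i$ and $c_v$ to be the same element of $\kappa$.
\end{proof}

\subsection{The reduction modulo $p$ of $V_x$}
\begin{proof}[Proof of th.~\ref{main}{\rm(iii)}]
Let $g$ be in the Weil group. For $v\in\B$, let $c_v(g)\in\kappa_v$ be the residue of $\mathrm t_\B(g)$. Let $w$ be a finite place of $F_i$ above $v$, with $P_w\neq T$. Computing the action of $\mathrm t_\B(g)$ on $n_w$ by \eqref{theta} and by lemma~\ref{key}(ii), we get
\begin{equation}\label{traces}
\vartheta_{\sigma_i}(g)=c_v(g)\quad\text{in }F_{i,w}.
\end{equation}
By lemma~\ref{glue}, the $\vartheta_{\sigma_i}(g)$ are all equal to one element of $\kappa$. Take $t=T\in F_1$ and $\theta_\Gamma=\chi_{\sigma_1}\mu_t\oplus\chi'_{\sigma_1}\mu_{t^{-1}}$. Then $\tr\theta_\Gamma=\vartheta_{\sigma_i}$ in every $F_i$. In particular $\tau_\Gamma=\alpha_iT+\alpha_i'T^{-1}$ in $F_i$, with $\alpha_i,\alpha'_i\in k^*$.

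Now let $v\in\B$ be any place. Choose $i$ and a finite place $w$ of $F_i$ above $v$, so that $\B=\B(\sigma_i,P_w)$. Then $v$ is a pole of $\tau_\Gamma$ if and only if $P_w=T$, that is, if and only if $\B$ is supersingular. Otherwise $c_v=\tr\theta_\Gamma$, by \eqref{traces}. If $x$ specialises to $y(v)$, the trace of the reduction of $V_x$ is the image of $\mathrm t_\B$ in the residue field of $y(v)$. This is the value of $c_v$ at $v$, as required.

It remains to prove the degree formula. Let $\B$ be a block that is not supersingular. For a $Z_\B/\varpi$-module on which $\mathrm t_\B(\phi)$ has finite kernel and cokernel, call \emph{index} the integer $\dim_k\mathrm{coker}-\dim_k\ker$. It is additive, and zero on finite modules. We compute in two ways the sum, over these blocks, of the indices of $\V(\Lambda_\B)/\varpi$.

First use a standard filtration of $\Lambda/\varpi$. By (B4), each piece $I(\sigma)$ contributes $\dim_kk[T,T^{-1}]/(\vartheta_\sigma(\phi))=2$. So the sum is $2\rk A$.

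Next use the $\tR_\B$-module structure. The module $\V(\Lambda_\B)/\varpi$ has length $2e_\Gamma$ at the end $\q$ attached to $(\Gamma,v)$. The ring $\tR_\B/\q$ has finite codimension in the ring of integers of $\kappa_v$, so its index is $[k(v):k]\,\mathrm{ord}_v(\tau_\Gamma)$. The places that occur are exactly those that are not poles of $\tau_\Gamma$. So the sum is $\sum_\Gamma2e_\Gamma[k(\Gamma):k(\tau_\Gamma)]$.
\end{proof}

\section{Application to the universal completion}\label{last}

\subsection{Closed subrepresentations}
\begin{prop}\label{simple}
The object $A$ is simple in $\C/\C_0$.
\end{prop}
\begin{proof}
Let $N\subset A$ be a closed subrepresentation. By prop.~\ref{local}, $m_\B(N)=\mathfrak a_\B\,m_\B(A)$ for an ideal $\mathfrak a_\B$ of $R_\B$. For $y\in\X_\B$, put $r(y)=0$ if $\mathfrak a_\B$ vanishes in the factor $\widehat\O_{\X,y}[1/p]$, and $r(y)=1$ otherwise.

Fix $\Gamma$, and let $N_\Gamma$ be the image of $(N\cap\Lambda)/\varpi$ in $\Lambda_\Gamma$. The quotient of $m_\B(\Lambda)$ by $m_\B(N\cap\Lambda)$ has no $\varpi$-torsion. So $m_\B^\circ(N\cap\Lambda)$ is the sum of the factors of $m_\B^\circ(\Lambda)$ at the points $y$ with $r(y)=1$. Thus $m_\B^\circ(N_\Gamma)$ is the sum of the $m_v$ with $r(y(v))=1$. In particular $N_\Gamma$ is stable under $\K^+$.

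Apply lemma~\ref{key} to the chain $0\subset N_\Gamma\subset\Lambda_\Gamma$. For each $i$, almost all $v$ lie under a finite place of $F_i$, and then $X_{i,v}\neq X_{i-1,v}$. Hence, if $N_\Gamma\neq0$, we have $r(y(v))=1$ for almost all $v$. Likewise, if $N_\Gamma\neq\Lambda_\Gamma$, we have $r(y(v))=0$ for almost all $v$. So $N_\Gamma$ is $0$ or $\Lambda_\Gamma$, and $r$ is constant on $\Gamma$.

Since $\X_k$ is connected, $r$ is constant. If $r=0$, then $N=0$. If $r=1$, every $m_\B(A/N)$ has finite dimension, and $A/N$ has rank $0$.
\end{proof}

\subsection{Endomorphisms}
\begin{prop}\label{field}
We have $\K=L(\PP)$.
\end{prop}
\begin{proof}
Let $h:A_D\to A$. Its component in $\Frac R_\B$ lies in $j_\B^*\O(D)$. Since $H^1(\PP,\O_\PP)=0$, some element of $H^0(\PP,\O(D))$ has the same polar parts as $h$. Subtracting it, we may assume that all components of $h$ lie in the $R_\B$. Subtracting a constant, we may assume that $h$ vanishes at a point $x_0\in\PP(L)$. We show that $h=0$.

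Suppose not. By prop.~\ref{max}, the maximum of $|h|_\q$ over the supersingular ends is non-zero. Replacing $h$ by $\varpi^nh^e$, for suitable $n\in\mathbf Z$ and $e\geq1$, we may assume that this maximum is $1$. Then $h\in\K^+$. By normality, its components lie in the $\tR_\B$.

Fix $\Gamma$, and let $a_i$ be the image of $h$ in $F_i$. By lemma~\ref{key}(ii), $a_i=h_v$ in $F_{i,w}$ for every finite place $w$ above $v$. By lemmas~\ref{glue} and~\ref{key}(iii), there is $h_\Gamma\in\kappa$ with $h_v=h_\Gamma$ for \emph{every} $v$. Each $h_v$ is integral, so $h_\Gamma$ has no pole and is algebraic over $k$.

Consequently, if $h$ vanishes at one closed point of $\Gamma$, then $h_\Gamma=0$ and $h$ vanishes at all of them. Now $h$ vanishes at the specialisation of $x_0$, and $\X_k$ is connected. So all the $h_\Gamma$ are zero. This means that $|h|_\q<1$ for every end, a contradiction.
\end{proof}

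\subsection{The equivalence of categories}
\begin{proof}[Proof of th.~\ref{coh}]
The functor $\Pi$ induces a functor from coherent sheaves modulo torsion, that is, from finite dimensional $L(\PP)$-vector spaces, to $\C/\C_0$. By prop.~\ref{simple} and~\ref{field}, this functor is fully faithful, and its image is stable under subobjects.

Let $N\subset\Pi(\F)$ be a closed subrepresentation. There is then a subsheaf $\F_1\subset\F$, with $\F/\F_1$ locally free, such that $N=\Pi(\F_1)$ in $\C/\C_0$. The image of $N$ in $\Pi(\F/\F_1)$ has rank $0$, so it vanishes by lemma~\ref{cofinite}(i). Thus $N\subset\Pi(\F_1)$, with quotient of rank $0$. Lemma~\ref{cofinite}(ii) gives $N=\Pi(\F')$.

To prove fullness, let $f:\Pi(\F_1)\to\Pi(\F_2)$ be a morphism. Its graph is $\Pi(\F')$ for some $\F'\subset\F_1\oplus\F_2$. Since $\Pi$ is exact and faithful, the projection $\F'\to\F_1$ is an isomorphism. So $\F'$ is the graph of a morphism of sheaves inducing $f$.

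Finally, every coherent sheaf is a quotient of some $\O(-d)^{\oplus n}\subset\O_\PP^{\oplus n}$. So the essential image of $\Pi$ consists exactly of the subquotients of the $\widehat\pi^{\oplus n}$.
\end{proof}

\begin{thebibliography}{DEG2}
\bibitem[BL]{BL} L.~Barthel, R.~Livn\'e, \emph{Irreducible modular representations of $\mathrm{GL}_2$ of a local field}, Duke Math. J. 75 (1994).
\bibitem[Bei]{Bei} A.~Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).
\bibitem[BB]{BB} L.~Berger, C.~Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\mathrm{GL}_2(\Q_p)$}, Ast\'erisque 330 (2010).
\bibitem[Br1]{Br1} C.~Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\mathrm{GL}_2(\Q_p)$, I}, Compositio Math. 138 (2003).
\bibitem[Br2]{Br2} C.~Breuil, \emph{Invariant $\mathscr L$ et s\'erie sp\'eciale $p$-adique}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
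\bibitem[Co1]{Co1} P.~Colmez, \emph{La s\'erie principale unitaire de $\mathrm{GL}_2(\Q_p)$}, Ast\'erisque 330 (2010), 213--262.
\bibitem[Co2]{Co2} P.~Colmez, \emph{Repr\'esentations de $\mathrm{GL}_2(\Q_p)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010), 281--509.
\bibitem[Co3]{Co3} P.~Colmez, \emph{Correspondance de Langlands locale $p$-adique et changement de poids}, J. Eur. Math. Soc. 21 (2019).
\bibitem[CD]{CD} P.~Colmez, G.~Dospinescu, \emph{Compl\'et\'es universels de repr\'esentations de $\mathrm{GL}_2(\Q_p)$}, Algebra Number Theory 8 (2014).
\bibitem[CDN]{CDN} P.~Colmez, G.~Dospinescu, W.~Nizio{\l}, \emph{Correspondance de Langlands locale $p$-adique et anneaux de Kisin}, arXiv:2204.11217.
\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[DEG1]{DEG1} A.~Dotto, M.~Emerton, T.~Gee, \emph{Localization of smooth $p$-power torsion representations of $\mathrm{GL}_2(\Q_p)$}, arXiv:2207.04671.
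\bibitem[DEG2]{DEG2} A.~Dotto, M.~Emerton, T.~Gee, \emph{A categorical $p$-adic Langlands correspondence for $\mathrm{GL}_2(\Q_p)$}, arXiv:2603.26887.
\bibitem[Em1]{Em1} M.~Emerton, \emph{$p$-adic $L$-functions and unitary completions of representations of $p$-adic reductive groups}, Duke Math. J. 130 (2005).
\bibitem[Em2]{Em2} M.~Emerton, \emph{Local-global compatibility in the $p$-adic Langlands programme for $\mathrm{GL}_{2/\Q}$}, preprint (2011).
\bibitem[Ki1]{Ki1} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Ki2]{Ki2} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\mathrm{GL}_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem[Liu]{Liu} Q.~Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press, 2002.
\bibitem[Pan]{Pan} L.~Pan, \emph{First covering of Drinfel'd upper half plane and Banach representations of $\mathrm{GL}_2(\Q_p)$}, arXiv:1510.03006.
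\bibitem[Pa]{Pa} V.~Pa\v sk\=unas, \emph{The image of Colmez's Montreal functor}, Publ. Math. IH\'ES 118 (2013).
\bibitem[PT]{PT} V.~Pa\v sk\=unas, S.-N.~Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\mathrm{GL}_2(\Q_p)$}, Forum Math. Sigma 9 (2021).
\bibitem[Pei]{Pei} Y.~Pei, \emph{Rev\^etements du demi-plan de Drinfeld et Langlands $p$-adique cat\'egorique}, arXiv:2506.08845.
\bibitem[Ro]{Ro} S.~Rozensztajn, \emph{On the locus of $2$-dimensional crystalline representations with a given reduction modulo $p$}, arXiv:1705.01060.
\bibitem[Sch]{Sch} P.~Schneider, \emph{Nonarchimedean functional analysis}, Springer, 2002.
\bibitem[Va]{Va} A.~Vanhaecke, \emph{Factorisation de la cohomologie de syst\`emes locaux $p$-adiques sur le demi-plan de Drinfeld}, arXiv:2510.24094.
\end{thebibliography}
\end{document}
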